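# Strichartz estimates on compact manifolds: logarithmic gains without curvature assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blair–Huang–Sogge and Huang–Sogge improved the Strichartz estimates of Burq–Gérard–Tzvetkov by a power of a logarithm, assuming nonpositive curvature. We obtain the full Huang–Sogge gain, endpoint included, on every compact manifold without conjugate points. Away from the endpoint we obtain a logarithmic gain on *every* compact manifold. In negative curvature we prove a stronger, square-summable estimate.

## 1. Introduction

Let $M$ be a smooth, compact, connected Riemannian manifold without boundary, of dimension $d\ge2$, and let $P=\sqrt{-\Delta}$. Throughout, $(p,q)$ is *admissible*:
$$\tfrac2p=d\big(\tfrac12-\tfrac1q\big),\qquad 2\le p<\infty,\quad q<\infty .$$
The diagonal exponent is $q_c=2(d+2)/d$.

### Previous results

For $f$ of frequency about $\lambda$, Burq, Gérard and Tzvetkov [BGT] proved
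$$\|e^{it\Delta}f\|_{L^p([0,1];L^q)}\lesssim\lambda^{1/p}\|f\|_2 .$$
To my knowledge, no improvement valid on all compact manifolds was known for any admissible pair.

For $p=q=q_c$, Blair, Huang and Sogge [BHS] gained a factor $(\log\lambda)^{-d/(d+2)^2}$ in nonpositive curvature and $(\log\lambda)^{-1/(d+2)}$ in negative curvature. The best result in either setting is due to Huang and Sogge [HS1]. In nonpositive curvature they proved a lossless estimate on intervals of length $\lambda^{-1}\log\lambda$, and hence a gain $(\log\lambda)^{-1/p}$, for all admissible pairs. Later extensions to noncompact manifolds [HSTZ] and to inhomogeneous estimates [HQ] keep the curvature assumption. Power gains are known in special geometries, such as tori [BD] and Zoll manifolds [HS2].

### New results

Let $\Phi^t$ be the geodesic flow and put
$$\Lambda(T)=T+\sup_{|t|\le T}\|d\Phi^t\|_{L^\infty(SM)} .$$
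Since $\Lambda(T)\le Ce^{CT}$, one can always take $T\approx\log\lambda$ in the following theorem.

**Theorem 1.** There is $c=c(d,p)>0$ with the following property. Let $\lambda\ge2$, and let $T\ge1$ be an integer with $\Lambda(T)\le\lambda^c$. Let $f=\mathbf 1_{[\lambda/2,2\lambda]}(P)f$ and $u=e^{it\Delta}f$. Then, with $C=C(M,p)$:

**(a)** If $M$ has no conjugate points,
$$\|u\|_{L^p([0,T/\lambda];L^q)}\le C\|f\|_2 .$$

**(b)** If $M$ is arbitrary and $p>2$,
$$\|u\|_{L^p([0,T/\lambda];L^q)}\le C\,T^{\frac1p-\frac1{dp}}\|f\|_2 .$$

**(c)** If $M$ has negative sectional curvature,
$$\sum_{j=0}^{T-1}\|u\|^2_{L^p([j/\lambda,(j+1)/\lambda];L^q)}\le C\|f\|_2^2 .$$

**Corollary 2.** Write $\|f\|_{(s)}=\|(1+P)^{1/p}(\log(2+P))^{-s}f\|_2$.

- (a) If $M$ has no conjugate points, $\|e^{it\Delta}f\|_{L^p([0,1];L^q)}\lesssim\|f\|_{(1/p)}$.
- (b) If $M$ is arbitrary and $p>2$, $\|e^{it\Delta}f\|_{L^p([0,1];L^q)}\lesssim\|f\|_{(1/(dp))}$.
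- (c) In negative curvature, $\|e^{it\Delta}f\|_{L^r([0,1];L^q)}\lesssim\|f\|_{(1/r)}$ for $2\le r\le p$.
- (d) If $\Lambda$ grows at most polynomially and $p>2$, then $\|e^{it\Delta}f\|_{L^p([0,1];L^q)}\lesssim\|f\|_{H^s}$ for some $s<1/p$.

*Proof.* Take $T\approx\log\lambda$, or a small power of $\lambda$ in case (d). Cover $[0,1]$ by $O(\lambda/T)$ intervals of length $T/\lambda$ and apply Theorem 1 on each. For (c), first use Hölder's inequality on each interval of length $1/\lambda$. Sum over dyadic $\lambda$ by Littlewood–Paley theory, as in [BGT]. ∎

Part (a) contains the main theorems of [BHS] and [HS1] under a strictly weaker hypothesis. Part (b) needs no geometric hypothesis. For example, the gain $(\log\lambda)^{-1/8}$ that [BHS] proves for nonpositively curved surfaces holds on every surface. Spheres show that the power of $T$ in (b) is optimal and that $p>2$ is necessary (§7). Part (c) replaces the $\ell^p$ sum of [HS1] by an $\ell^2$ sum. On a negatively curved surface this improves the $L^2_tL^4_x$ gain from $(\log\lambda)^{-1/4}$ to $(\log\lambda)^{-1/2}$.

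I do not improve the factor $(\lambda/\log\lambda)^{1/p}$ for the admissible norm itself in negative curvature. At the endpoint, that would improve Bérard's sup-norm bound for eigenfunctions.

### Method

We reduce the problem to a Schrödinger equation with quadratic potential along a single geodesic (Theorem 10). The splitting at height $\lambda^{d/4}$ and the idea of reducing to narrow phase-space pieces come from [BHS, HS1], where the former is credited to Bourgain. In place of their bilinear estimates and comparison geometry we use wave packets and decoupling. Part (b) rests on the fact that a packet always disperses *along* its geodesic.

We quote three results. Let $h=1/\lambda$ and $U(t)=e^{ith\Delta/2}$.

**(T1)** [BGT] Let $\beta\in C_c^\infty(0,\infty)$. The kernel of $\beta(hP)$ is $O(h^{-d}(1+d(x,y)/h)^{-N})$ for every $N$. For some $t_*>0$,
$$\|U(t)\beta(hP)\|_{L^1\to L^\infty}\lesssim(h|t|)^{-d/2},\qquad |t|\le t_* .$$
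Moreover $\|U\beta(hP)f\|_{L^p([0,1];L^q)}\lesssim h^{-1/p}\|f\|_2$.

**(T2)** [KT] If $\|V(t)\|_{L^2\to L^2}\le1$ and $\|V(t)V(s)^*\|_{L^1\to L^\infty}\le|t-s|^{-d/2}$ on an interval, then $\|Vf\|_{L^pL^q}\le C_{d,p}\|f\|_2$ there.

**(T3)** [BD] Let $\eta_j\in\mathbb R^d$ be $\ell$-separated, with $|\eta_j|\le R\ell$ and $R\ge1$. If $F_j$ has Fourier support in
$$\{(\omega,\eta):|\eta-\eta_j|\le\ell,\ |\omega+|\eta|^2/2|\le\ell^2\},$$
then $\|\sum F_j\|_{L^{q_c}(\mathbb R^{1+d})}\le C_\epsilon R^\epsilon(\sum\|F_j\|_{q_c}^2)^{1/2}$ for every $\epsilon>0$.

For $r\in\{2,p\}$ set
$$\|u\|_{X_r}=\Big(\sum_{j=0}^{T-1}\|u\|^r_{L^p([j,j+1];L^q)}\Big)^{1/r}.$$
We identify $TM$ with $T^*M$. The set $\Omega=\{(x,\xi):\frac1{20}\le|\xi|\le20\}$ carries the path distance of the Sasaki metric.

## 2. The model equation along a geodesic

Let $z\in\Omega$ generate the geodesic $x(t)$, of speed $v$. Choose a parallel orthonormal frame whose last vector is $\dot x/v$. Let $R(t)$ be the $(d-1)\times(d-1)$ matrix for which normal Jacobi fields solve $\ddot Y+RY=0$. It is symmetric and uniformly bounded. Let $W(t)=W_z(t)$ be the unitary propagator of
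$$i\partial_tw=H(t)w,\qquad H(t)=-\tfrac12\Delta_y+\tfrac12\langle R(t)y',y'\rangle,\qquad y=(y',y_d)\in\mathbb R^d .$$
Define $A(t,s)$ by $\partial_t^2A+RA=0$, $A(s,s)=0$, $\partial_tA(s,s)=I$.

The operator $W(t)$ is metaplectic [F, Ch. 4]. Conjugation by it acts linearly on $(y,-i\partial_y)$ through the matrix of $d\Phi^t(z)$. The kernel of $W(t)W(s)^*$ has modulus $(2\pi)^{-d/2}|(t-s)\det A(t,s)|^{-1/2}$ whenever this is finite. By interpolation,
$$\|W(t)W(s)^*\|_{L^{q'}\to L^q}\le|(t-s)\det A(t,s)|^{-2/(dp)}.\tag{2.1}$$

We recall some facts about Jacobi fields. First, $A(s,t)=-A(t,s)^{\mathsf T}$. By Sturm–Morse comparison, the zero set $\mathcal Z_s$ of $\det A(\cdot,s)$ has $O(1)$ points in each unit interval, and none with $0<|t-s|<c_0$, for some $c_0=c_0(M)>0$.

Off $\mathcal Z_s$, the matrix $Z_s(t)=\partial_tA(t,s)A(t,s)^{-1}$ is symmetric and solves $\dot Z+Z^2+R=0$. For a unit vector $e$, the function $\zeta=\langle Z_se,e\rangle$ satisfies $\dot\zeta\le C-\zeta^2$. Comparison with $\coth$, forwards and backwards in time, gives L. Green's bound
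$$\|Z_s(t)\|\lesssim1+\operatorname{dist}(t,\mathcal Z_s)^{-1}.\tag{2.2}$$
Finally, for $Y=A(\cdot,0)$, constancy of the Wronskian gives
$$Y(t)^{\mathsf T}\big(\partial_tA(t,s)-Z_0(t)A(t,s)\big)=Y(s)^{\mathsf T}.\tag{2.3}$$

**Proposition 3.** Uniformly in $z\in\Omega$ and $T\geq 1$:

- (a) without conjugate points, $\|W\|_{L^2\to X_p}\lesssim1$;
- (b) on any $M$, $\|W\|_{L^2\to X_p}\lesssim T^{\frac1p-\frac1{dp}}$;
- (c) in negative curvature, $\|W\|_{L^2\to X_2}\lesssim1$.

*Proof.* (a) Suppose $\det Y\ne0$ on $(0,t_1)$. Put $\mathbf A(t,s)=A(t,s)\oplus(t-s)$ and $\mathbf Y=\mathbf A(\cdot,0)$. Integrating (2.3) gives
$$\mathbf A(t,s)=\mathbf Y(t)\Big(\int_s^t(\mathbf Y^{\mathsf T}\mathbf Y)^{-1}\Big)\mathbf Y(s)^{\mathsf T}.$$
Let $m=(\det\mathbf Y)^{1/d}$, and define a new time by $d\vartheta=m^{-2}dt$. As in the Berger–Kazdan inequality, Minkowski's determinant inequality gives
$$|\det\mathbf A(t,s)|^{1/d}\ge m(t)m(s)|\vartheta(t)-\vartheta(s)| .$$
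So the lens-transformed family $V(\vartheta)f(y)=m(t)^{d/2}(W(t)f)(m(t)y)$ satisfies the hypotheses of (T2). By admissibility, $\|Vf\|_q^p\,d\vartheta=\|Wf\|_q^p\,dt$. Hence
$$\|Wf\|_{L^p((0,t_1);L^q)}\le C_{d,p}\|f\|_2 .$$
This proves (a). Taking $t_1=c_0$ and translating in time, we also get a uniform bound on unit intervals for every $M$.

(b) Consider $WW^*:L^{p'}L^{q'}\to L^pL^q$. Equal or adjacent unit intervals contribute $O(1)$. For the other pairs, take determinants in (2.3) and multiply by the same identity with $s$ and $t$ exchanged. The factors $\det Y$ cancel, and for almost every $(t,s)$
$$|\det A(t,s)|^{-2}=|\det(Z_s(t)-Z_0(t))|\,|\det(Z_t(s)-Z_0(s))| .$$
Thus for $|t-s|\ge1$ the right side of (2.1) is at most $(\Gamma(t,s)\Gamma(s,t))^{1/p}$, where
$$\Gamma(t,s)=\mathbf 1_{|t-s|\ge1}|t-s|^{-1/d}\|Z_s(t)-Z_0(t)\|^{(d-1)/d}.$$
Since $(d-1)/d<1$, (2.2) gives $\Gamma_*:=\sup_{s\in[0,T]}\int_0^T\Gamma(t,s)\,dt\lesssim T^{1-1/d}$.

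Let $F,G\ge0$ have norm one in $L^{p'}[0,T]$. Hölder's inequality bounds $\iint(\Gamma(t,s)\Gamma(s,t))^{1/p}F(s)G(t)$ by
$$\Big(\iint\Gamma(t,s)F(s)^{p'}\Big)^{\frac1p}\Big(\iint\Gamma(s,t)G(t)^{p'}\Big)^{\frac1p}\Big(\iint F(s)^{p'}G(t)^{p'}\Big)^{1-\frac2p}\le\Gamma_*^{2/p}.$$
This proves (b).

(c) Rauch's theorem gives $|\det A(t,s)|\gtrsim e^{c_1|t-s|}$ for $|t-s|\ge1$, with $c_1>0$. By (2.1), the blocks of $WW^*$ between unit intervals decay exponentially. Schur's test finishes the proof. ∎

## 3. Wave packets

Let $0<\epsilon<1/100$, to be fixed at the end in terms of $d$ and $p$. Put $\rho=h^{-\epsilon}$. We take $h$ small and assume from now on that
$$T+\sup_{|t|\le2T}\|d\Phi^t\|_{L^\infty(\Omega)}\lesssim\rho^{1/2}.\tag{H}$$
Constants in $\lesssim$ may depend on $M,p,\epsilon$. Exponents $C$ in $\rho^C$ depend only on $d$. We write $A\lessapprox B$ if $A\lesssim h^{-\gamma(\epsilon)}B$, where the function $\gamma$ depends only on $d,p$ and tends to $0$ with $\epsilon$. In particular $T\lessapprox1$. *Negligible* means $O(h^N)$ for every $N$.

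In §§3–4, except in Lemma 5, the constants depend on $M$ only through bounds on the curvature and its derivatives, a lower bound on the injectivity radius, and the constants in (H) and in $\operatorname{vol}M\lesssim h^{-d}$.

### The frame

Take a maximal $h^{1/2}$-separated set $\{x_j\}\subset M$. Choose real $\chi_j\in C_c^\infty(B(x_j,2h^{1/2}))$ with $\sum\chi_j^2=1$ and $\partial^\alpha\chi_j=O(h^{-|\alpha|/2})$. In normal coordinates at $x_j$, with volume density $J_j$, define
$$\phi_\nu=(2\pi h^{1/2})^{-d/2}\chi_jJ_j^{-1/2}e^{i\mathbf k\cdot x/h^{1/2}},\qquad\nu=(j,\mathbf k),\ \mathbf k\in\mathbb Z^d .$$
Its centre is $z_\nu=(x_\nu,\xi_\nu)=(x_j,h^{1/2}\mathbf k)$. By Fourier series, $\sum|\langle f,\phi_\nu\rangle|^2=\|f\|_2^2$. Therefore
$$f=\sum\langle f,\phi_\nu\rangle\phi_\nu,\qquad\Big\|\sum c_\nu\phi_\nu\Big\|_2\le\|c\|_{\ell^2}.$$
Let $\mathcal N=\{\nu:z_\nu\in\Omega\}$. For $1\le L\le h^{-1/2}$, a ball of radius $Lh^{1/2}$ in $\Omega$ contains $O(L^{2d})$ centres.

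Fix a real $\beta\in C_c^\infty(\frac1{10},10)$ equal to $1$ on $[\frac18,8]$, and write $\beta$ also for $\beta(hP)$. Call $f$ *band-limited* if $f=\mathbf 1_{[1/10,10]}(hP)f$. Direct differentiation gives
$$\|(h^2P^2-|\xi_\nu|^2)^N\phi_\nu\|_2\lesssim_N(h^{1/2}\langle\xi_\nu\rangle^2)^N .$$
For band-limited $f$, integration by parts also gives $|\langle f,\phi_\nu\rangle|\lesssim_N\langle\xi_\nu\rangle^{-N}\|f\|_2$. Hence, up to errors negligible in every Sobolev norm:

- the expansion of a band-limited $f$ involves only $\nu\in\mathcal N$;
- if $f=\mathbf 1_{[1/2,2]}(hP)f$, it involves only $\frac14\le|\xi_\nu|\le4$, and $\beta\phi_\nu=\phi_\nu$ for these $\nu$.

### Moving coordinates

For $z\in\Omega$, let $\Psi(x',s)$ be Fermi coordinates along its geodesic, built from the frame of §2, with $s$ the arclength. On balls of a fixed small radius centred on the axis they form a bounded family of charts. In them
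$$\Delta=(\delta^{jk}+a^{jk})\partial_j\partial_k+b^j\partial_j ,$$
where $a^{jk}=O(|x'|^2)$, $b^j=O(|x'|)$ and $v^2a^{dd}(x',vt)=\langle R(t)x',x'\rangle+O(|x'|^3)$. For $|y|\ll h^{-1/2}$ set
$$\mathcal G_zu(t,y)=h^{d/4}e^{-i(v^2t/2+vh^{1/2}y_d)/h}\,u\big(t,\Psi(h^{1/2}y',vt+h^{1/2}y_d)\big).$$
The chain rule gives
$$\mathcal G_z\big(i\partial_t+\tfrac h2\Delta\big)=\big(i\partial_t+\tfrac12\Delta_y+\mathcal B\big)\mathcal G_z,\qquad\mathcal B=\tfrac12a^{jk}\nabla_j\nabla_k+\tfrac12h^{1/2}b^j\nabla_j,\tag{3.1}$$
where $\nabla_j=\partial_{y_j}+ivh^{-1/2}\delta_{jd}$. Taylor expansion of the coefficients yields
$$\tfrac12\Delta_y+\mathcal B=-H(t)+\sum_{l=1}^{N-1}h^{l/2}B_l(t)+\mathcal R_N .\tag{3.2}$$
Here $B_l$ is a polynomial in $(y,\partial_y)$ of degree at most $l+2$, with bounded coefficients. The operator $\mathcal R_N$ has order two, and its coefficients and their $y$-derivatives are $O(h^{N/2}\langle y\rangle^{N+2})$.

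For $\nu\in\mathcal N$ write $u_\nu(t)=U(t)\phi_\nu$ and $(x_\nu(t),\xi_\nu(t))=\Phi^t(z_\nu)$. The next lemma is the usual coherent-state expansion (compare [CR]).

**Lemma 4.** Let $|t|\le2T$. Outside $B(x_\nu(t),\rho h^{1/2})$, $u_\nu(t)$ and all its derivatives are negligible. In any chart from a bounded family that contains this ball,
$$u_\nu(t,x)=h^{-d/4}e^{i\xi_\nu(t)\cdot(x-x_\nu(t))/h}\,a\big(h^{-1/2}(x-x_\nu(t))\big),\qquad|\partial^\alpha a|\lesssim_\alpha\rho^{d+|\alpha|}.$$

*Proof.* A change of chart alters the phase by $h^{-1}$ times a smooth function vanishing to second order at $x_\nu(t)$. This preserves the stated bounds, so we may work with $\mathcal G=\mathcal G_{z_\nu}$. For the same reason, $\psi_0=\mathcal Gu_\nu(0)$ lies in a bounded subset of $C_c^\infty$. Define
$$\psi_n(t)=i\sum_{l=1}^n\int_0^tW(s)^*B_l(s)W(s)\psi_{n-l}(s)\,ds,\qquad w=W(t)\sum_{n<N}h^{n/2}\psi_n(t).$$
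By (H), $W^*B_lW$ is a polynomial in $(y,\partial_y)$ with coefficients $O(\rho^{(l+2)/2})$. Inductively, $\psi_n=O(\rho^{2n})$ in Schwartz space. Since $h^{1/2}\rho^2\le h^{1/4}$, the sum $\sum h^{n/2}\psi_n$ is bounded in Schwartz space. Using (H) again,
$$\|y^\alpha\partial^{\alpha'}w(t)\|_2\lesssim\rho^{(|\alpha|+|\alpha'|)/2}.$$
Thus $w$ is negligible for $|y|\ge\rho/4$, and $|\partial^\alpha w|\lesssim\rho^{d+|\alpha|}$.

Cut $w$ off to $|y|\le\rho/2$ and transfer it to $M$. By (3.1) and (3.2), the result has initial value $\phi_\nu$ and solves the equation up to $O(h^{N/4-C_k})$ in $H^k(M)$, with $C_k$ independent of $N$. Since $U(t)$ preserves $H^k$ and $N$ is arbitrary, Duhamel's formula completes the proof. ∎

**Lemma 5.** If $z,\tilde z\in\Omega$ generate the geodesics $x(t),\tilde x(t)$, then
$$|\{t\in[0,T]:d(x(t),\tilde x(t))\le\delta\}|\lesssim\rho\,\delta/\operatorname{dist}(z,\tilde z).$$

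*Proof.* By (H), the phase-space distance stays above some $D\gtrsim\rho^{-1/2}\operatorname{dist}(z,\tilde z)$. If $D\lesssim\delta$, use $T\lesssim\rho^{1/2}$. Otherwise, at a time $t_0$ in the set, the coordinate velocities differ by some $V\gtrsim D$. On a short fixed interval around $t_0$ the accelerations differ by $O(V)$, so
$$|x(t)-\tilde x(t)|\ge V|t-t_0|/2-O(\delta).$$
Each such interval contributes $O(\delta/D)$, and $O(T)$ of them cover the set. ∎

## 4. A refined Strichartz inequality

The following inequality is modelled on the refined Strichartz and decoupling inequalities of [DGL, GIOW]; see [ILX] for a variable-coefficient version. We prove the form we need directly from (T3).

**Proposition 6.** There is $D=D(\epsilon)$ such that the following holds. For $0\ne c\in\ell^2(\mathcal N)$ let $u=\sum c_\nu u_\nu$ and
$$\mu(t,x)=\sum_\nu|c_\nu|^2\Big(\mathbf 1\{d(x,x_\nu(t))\le D\rho h^{1/2}\}+h^{10d}\Big).\tag{4.1}$$
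Then
$$\int_0^T\!\!\int_M|u|^{q_c}\mu^{-2/d}\lessapprox h^{-1}\|c\|^2 .$$

*Proof.* **Scales.** Let $L_k=h^{-2^{-k-1}}$, so that $L_{k+1}^2=L_k$. Let $K\le\log_2(1/\epsilon)$ be the first index with $L_K\le\rho$.

Define nested partitions of $\mathcal N$. Put $\mathcal P_0=\{\mathcal N\}$. To obtain $\mathcal P_k$, choose a maximal $L_kh^{1/2}$-separated subset of $\Omega$, and split each member of $\mathcal P_{k-1}$ according to the point of that subset nearest to $z_\nu$.

For $\theta\in\mathcal P_k$, let $c_\theta$ be the restriction of $c$ to $\theta$, and omit $\theta$ if $c_\theta=0$. Let $u_\theta=\sum_{\nu\in\theta}c_\nu u_\nu$. Define $\mu_\theta$ by (4.1), using $c_\theta$ and $D_k=20(K-k+1)$. Take $D=D_0$, and put
$$\mathcal I_k=\sum_{\theta\in\mathcal P_k}\int_{-k/K}^{T+k/K}\!\!\int_M|u_\theta|^{q_c}\mu_\theta^{-2/d}.$$

Each $\theta\in\mathcal P_K$ has $O(\rho^{2d})$ elements, so Lemma 4 gives $|u_\theta|^2\lesssim\rho^Ch^{-d/2}\mu_\theta$. Since $q_c=2+4/d$ and $\|u_\theta(t)\|_2\le\|c_\theta\|$, we get $\mathcal I_K\lesssim\rho^Ch^{-1}\|c\|^2$. As $\epsilon K\to0$ with $\epsilon$, it suffices to prove
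$$\mathcal I_k\lesssim\rho^C\mathcal I_{k+1}+\|c\|^2,\qquad k<K.\tag{4.2}$$

**Boxes.** Fix $\theta\in\mathcal P_k$, denote its children by $\theta'$, and put $L=\rho L_k$. The distance between two trajectories from $\theta$ changes at rate $O(Lh^{1/2})$. This follows from (H) for $k\ge1$ and is trivial for $k=0$. In time $O(1/L)$ the distance therefore changes by $O(h^{1/2})$.

For each $t_0\in L^{-1}\mathbb Z\cap[-k/K,T+k/K]$, choose a maximal $h^{1/2}$-separated subset of $\{x_\nu(t_0):\nu\in\theta\}$. For each chosen index $\nu_0$ define
$$Q=\{|t-t_0|\le1/L,\ d(x,x_{\nu_0}(t))\le2\rho h^{1/2}\},$$
$$Q^*=\{|t-t_0|\le2/L,\ d(x,x_{\nu_0}(t))\le10\rho h^{1/2}\}.$$
By the preceding paragraph, $u_\theta$ is negligible on the part of the integration domain outside $\bigcup Q$, and the sets $Q^*$ have overlap $O(\rho^d)$. Also, if the tube of radius $D_{k+1}\rho h^{1/2}$ about a trajectory from $\theta$ meets $Q^*$, then the tube of radius $D_k\rho h^{1/2}$ contains $Q$. Hence
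$$\sum_{\theta'}m_{\theta'}\le\inf_Q\mu_\theta,\qquad\text{where } m_{\theta'}=\sup_{Q^*}\mu_{\theta'} .\tag{4.3}$$

**Fourier supports.** Fix $Q$ and let $\mathcal G=\mathcal G_{z_{\nu_0}}$. Take a bump $\chi=\chi_0(L(t-t_0),y/\rho)$ equal to $1$ on $Q$ and supported in $Q^*$. Discard those $\nu\in\theta$ with $d(x_\nu(t_0),x_{\nu_0}(t_0))>12\rho h^{1/2}$, since they are negligible on $Q^*$. For the others put, in Fermi coordinates,
$$\eta_\nu=h^{-1/2}(\xi_\nu(t_0)-ve_d)=O(L),\qquad\tilde w_\nu=e^{-i(\eta_\nu\cdot y-t|\eta_\nu|^2/2)}\mathcal Gu_\nu .$$
The first derivatives of the metric vanish on the axis, so $|\dot\xi_\nu|\lesssim\rho h^{1/2}$ for $|t-t_0|\le2/L$. Lemma 4 then gives $\partial_y^\alpha\tilde w_\nu=O(\rho^{d+|\alpha|})$. By (3.1),
$$\big(i\partial_t+\tfrac12\Delta_y+i\eta_\nu\cdot\partial_y+\mathcal B_\nu\big)\tilde w_\nu=0,$$
where $\mathcal B_\nu$ is $\mathcal B$ with $\nabla$ replaced by $\partial_y+ih^{-1/2}\xi_\nu(t_0)$. Because $a^{jk}$ vanishes to second order on the axis, the coefficients of $\mathcal B_\nu$ and all their $(t,y)$-derivatives are $O(\rho^2)$ on $Q^*$. Therefore
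$$\partial_t^n\partial_y^\alpha(\chi\tilde w_\nu)=O\big(\rho^{d+|\alpha|}(\rho^4L)^n\big).$$
Up to a negligible $L^{q_c}$ error, $\chi\mathcal Gu_\nu$ thus has Fourier support in
$$|\eta-\eta_\nu|\le\rho^2,\qquad|\omega+|\eta_\nu|^2/2|\le\rho^5L=(\rho^3L_{k+1})^2 .$$
Within one child $\theta'$, the $\eta_\nu$ differ by $O(\rho L_{k+1})$. Let $\eta_{\theta'}$ be one of them. Then $\chi\mathcal Gu_{\theta'}$ has, up to a negligible error, the Fourier support required in (T3), with $\ell$ a large constant times $\rho^3L_{k+1}$.

**Decoupling.** If $|\eta_{\theta'}-\eta_{\theta''}|\le\ell$, the corresponding centres are $O(\ell h^{1/2})$ apart at time $t_0$. They are therefore $O(\rho\ell h^{1/2})$ apart at time $0$. For a given $\theta'$ this allows only $O(\rho^{8d})$ children $\theta''$. So the children split into $O(\rho^{8d})$ families with $\ell$-separated frequencies, and (T3) gives
$$\|u_\theta\|_{L^{q_c}(Q)}^2\lesssim\rho^C\sum_{\theta'}\|u_{\theta'}\|^2_{L^{q_c}(Q^*)}+O(h^\infty)\|c_\theta\|^2 .$$
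By Hölder's inequality,
$$\Big(\sum_{\theta'}\|u_{\theta'}\|^2_{L^{q_c}(Q^*)}\Big)^{q_c/2}\le\Big(\sum_{\theta'}m_{\theta'}\Big)^{2/d}\sum_{\theta'}m_{\theta'}^{-2/d}\|u_{\theta'}\|^{q_c}_{L^{q_c}(Q^*)} .$$
With (4.3) and $\mu_\theta\ge h^{10d}\|c_\theta\|^2$, this yields
$$\int_Q|u_\theta|^{q_c}\mu_\theta^{-2/d}\lesssim\rho^C\sum_{\theta'}\int_{Q^*}|u_{\theta'}|^{q_c}\mu_{\theta'}^{-2/d}+O(h^\infty)\|c_\theta\|^2 .$$
Summing over $Q$ and $\theta$ proves (4.2). ∎

**Corollary 7.** Let $p>2$. There is $\sigma=\sigma(d,p)>0$ such that, if $f$ is band-limited with $\|f\|_2\lesssim1$ and $I$ is an interval of length $\tau\in[h^{1/2},1]$, then
$$\|Uf\|_{L^p(I;L^q)}\lessapprox h^{-1/p}m^\sigma,\qquad m=\sup_{t\in I,\,x\in M}\|U(t)f\|_{L^2(B(x,\sqrt{h\tau}))}.$$

*Proof.* We first show that
$$\|Uf\|_{L^{q_c}(I\times M)}^{q_c}\lessapprox h^{-1}m^{4/d}\|f\|_2^2 .\tag{4.4}$$
Suppose $I=[0,1]$ and $\|f\|_2=1$. Covering $M$ by balls shows $m^2\gtrsim h^{3d/2}$. Take $c_\nu=\langle f,\phi_\nu\rangle=\langle U(t)f,u_\nu(t)\rangle$. Lemma 4 and Bessel's inequality for the family $u_\nu(t)$ give
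$$\mu(t,x)\lesssim\|U(t)f\|^2_{L^2(B(x,(D+1)\rho h^{1/2}))}+h^{10d}\lessapprox m^2 .$$
So (4.4) follows from Proposition 6 with $T=1$.

For general $\tau$, apply this case to the metric $\tau^{-2}g$, with parameter $h/\tau\le h^{1/2}$ and time $t/\tau$. These metrics satisfy the uniformity conditions of §3, and (4.4) is invariant under this rescaling.

Finally, if $q\ne q_c$, interpolate (4.4) with the $L^\infty L^2$ bound when $q<q_c$. When $q>q_c$, interpolate with (T1) at an admissible pair with larger $q$, which exists because $p>2$. ∎

## 5. Thin sets

Fix $\kappa\in(0,1)$ depending only on $d$ and $p$.

**Proposition 8.** Assume that $p>2$ or that $M$ has no conjugate points, and let $\epsilon$ be small. If $E\subset[0,T]\times M$ has time slices of measure $|E_t|\le h^{d/2+2\kappa}$, then
$$\|\mathbf 1_EU\beta f\|_{X_2}\lesssim h^{-1/p}\|f\|_2 .$$

The proof uses two fixed-time estimates. The first expresses dispersion along geodesics. The second is a bound of Bérard's type.

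**Lemma 9.** Let $1\le|t|\le T$.

(i) On any $M$, for $h^{1/2}\le\tau\le1$ and $x,y\in M$,
$$\|\mathbf 1_{B(x,\sqrt h)}\,U(t)\beta\,\mathbf 1_{B(y,\sqrt{h\tau})}\|_{L^2\to L^2}\lessapprox\tau^{1/4}.$$

(ii) Without conjugate points, $\|U(t)\beta\|_{L^1\to L^\infty}\lessapprox h^{-d/2}$.

*Proof.* For a base point $x_j$ let $F(\xi)=\exp_{x_j}(t\xi)$, and set
$$S_j=\{\mathbf k:(j,\mathbf k)\in\mathcal N,\ d(F(h^{1/2}\mathbf k),x)\le2\rho h^{1/2}\},$$
$$\Sigma_j=\{\xi:\tfrac1{20}\le|\xi|\le20,\ d(F(\xi),x)\le3\rho h^{1/2}\}.$$
By (H), $\Sigma_j$ contains a fixed proportion of the ball $B(h^{1/2}\mathbf k,h^{1/2}/2)$ for each $\mathbf k\in S_j$.

(i) A geodesic of length $20|t|$ spends arclength $O(|t|\rho h^{1/2})$ in $B(x,3\rho h^{1/2})$. So each ray from the origin meets $\Sigma_j$ in a set of length $O(\rho h^{1/2})$. Integrating in polar coordinates, we find that
$$\text{a ball of radius }L\ge1\text{ contains }O(\rho L^{d-1})\text{ points of }S_j.\tag{5.1}$$

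Let $f$ be supported in $B(y,\sqrt{h\tau})$, with $\|f\|_2=1$. Let $\chi$ be a real bump at scale $\sqrt{h\tau}$ that equals $1$ on $B(y,2\sqrt{h\tau})$. By (T1), $\beta f-\chi\beta f$ is negligible. Expanding $\beta f$ in the frame and using Lemma 4,
$$\|U(t)\beta f\|^2_{L^2(B(x,\sqrt h))}\lesssim\sum_j\sum_{\mathbf k\in S_j}|\langle\beta f,\chi\phi_{j,\mathbf k}\rangle|^2+O(h^\infty).$$
Only $O(1)$ values of $j$ contribute. For each of them, integration by parts gives
$$|\langle\chi\phi_{j,\mathbf k},\chi\phi_{j,\mathbf k'}\rangle|\lesssim_N\tau^{d/2}(1+\tau^{1/2}|\mathbf k-\mathbf k'|)^{-N}.$$
By (5.1) and Schur's test, this Gram matrix on $S_j$ has norm $O(\rho\tau^{1/2})$. This proves (i).

(ii) Let $Y$ be a Jacobi field with $Y(0)=0$. By (2.2) and (H),
$$|Y(t)|\gtrsim|Y(t)|+|\dot Y(t)|\gtrsim\rho^{-1/2}|\dot Y(0)| .$$
Hence $|\det dF|\gtrsim\rho^{-d/2}$ on $\Sigma_j$.

The map $\exp_{x_j}$ is the universal covering. The lifts of a point are uniformly separated in the lifted metric, and by (H) a ball of radius $20T+1$ in the cover has volume $O(\rho^C)$. So $F$ is $O(\rho^C)$-to-one on $\Sigma_j$. The area formula gives $|\Sigma_j|\lessapprox h^{d/2}$, and therefore $\#S_j\lessapprox1$.

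By Lemma 4, the kernel $\sum_{\nu\in\mathcal N}u_\nu(t,x)\overline{\phi_\nu(y)}$ is then $\lessapprox h^{-d/2}$ in modulus. Apply it to $\beta f$ and use $\|\beta f\|_1\lesssim\|f\|_1$. ∎

*Proof of Proposition 8.* For an interval $I$, let $V_I=\mathbf 1_{E\cap(I\times M)}U\beta$, viewed as a map $L^2\to L^pL^q$. Write $V_j=V_{[j,j+1]}$. By (T1), $\|V_j\|\lesssim h^{-1/p}$. By duality, Schur's test and $T\lessapprox1$, it suffices to prove
$$\|V_jV_k^*\|\lessapprox h^{-2/p+\delta},\qquad|j-k|\ge2,\tag{5.2}$$
for some $\delta>0$ independent of $\epsilon$.

For any operator $S$, Hölder's inequality and admissibility give
$$\|\mathbf 1_{E_t}S\mathbf 1_{E_s}\|_{L^{q'}\to L^q}\le h^{-2/p+4\kappa/q}\,h^{d/2}\|S\|_{L^1\to L^\infty}.\tag{5.3}$$
If there are no conjugate points, (5.2) follows from this and Lemma 9(ii).

Now let $M$ be arbitrary and $p>2$. Divide $[k,k+1]$ into equal intervals $I$ of length $\tau\approx h^{\kappa/(dq)}$. Suppose $I,I'$ are distinct, nonadjacent, and lie in a common interval of length $t_*$. Then (T1) and (5.3) give
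$$\|V_IV_{I'}^*\|\lesssim h^{-2/p+4\kappa/q}\tau^{-d/2}\lesssim h^{-2/p}\tau .$$
Apply Schur's test on each of $O(1)$ groups of consecutive intervals to obtain
$$\sum_I\|V_If\|^2\lesssim h^{-2/p}\|f\|_2^2.\tag{5.4}$$

Let $s\in[j,j+1]$ and $f=U(-s)\psi$, where $\|\psi\|_2=1$ and $\psi$ is supported in a ball $B$ of radius $\sqrt h$. By the adjoint of Lemma 9(i), for $t\in[k,k+1]$ the $L^2$ norm of $U(t)\beta f$ on any ball of radius $\sqrt{h\tau}$ is $\lessapprox\tau^{1/4}$. Corollary 7 gives $\|V_If\|\lessapprox h^{-1/p}\tau^{\sigma/4}$ for each $I$. Since $\|V_kf\|^p=\sum_I\|V_If\|^p$, (5.4) now yields
$$\|V_kU(-s)\mathbf 1_B\|\lessapprox h^{-1/p}\tau^{\sigma_1},\qquad\sigma_1=\frac{\sigma(p-2)}{4p}>0 .$$

Finally, let $\|G\|_{L^{p'}L^{q'}}=1$ and $f_1=h^{1/p}V_k^*G$. Then $f_1$ is band-limited and $\|f_1\|_2\lesssim1$. The adjoint of the last estimate says that $\|U(s)f_1\|_{L^2(B)}\lessapprox\tau^{\sigma_1}$ for all such $s$ and $B$. Apply Corollary 7 on $[j,j+1]$, and recall that $\beta$ is bounded on $L^q$. We get $\|V_jf_1\|\lessapprox h^{-1/p}\tau^{\sigma\sigma_1}$, which is (5.2). ∎

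## 6. Reduction to one geodesic

**Theorem 10.** Assume that $p>2$ or that $M$ has no conjugate points. Let $\epsilon=\epsilon(d,p)$ be small enough, and assume (H). Then, for $r\in\{2,p\}$ and $f=\mathbf 1_{[1/2,2]}(hP)f$,
$$\|Uf\|_{X_r}\lesssim h^{-1/p}\mathcal K\|f\|_2,\qquad\mathcal K=1+\sup_{z\in\Omega}\|W_z\|_{L^2\to X_r}.$$

*Proof.* Let $\|f\|_2=1$. Put $c_\nu=\langle f,\phi_\nu\rangle$ for $\frac14\le|\xi_\nu|\le4$, and $c_\nu=0$ otherwise. Set
$$\delta_1=\frac1{100p},\qquad\delta_2=\frac{2\delta_1}{2d+1},\qquad\kappa=\frac{\delta_2}{24dq}.$$
Up to a negligible error $Uf=u^\flat+u^\sharp$, where $u^\flat$ collects the terms $c_\nu u_\nu$ with $|c_\nu|<h^{\delta_1}$. The sum $u^\sharp$ has at most $h^{-2\delta_1}$ terms.

Call a function *harmless* if its $L^p([0,T];L^q)$ norm is $\lessapprox h^{-1/p+\delta}$ for some $\delta=\delta(d,p)>0$. Once $\epsilon$ is small, such a function has $X_r$ norm $O(h^{-1/p})$.

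**Step 1: large values of $u^\flat$.** Let $E=\{|u^\flat|>h^{-d/4-\kappa}\}$. Since $\|u^\flat(t)\|_2\le1$, we have $|E_t|\le h^{d/2+2\kappa}$. Also $\beta u^\flat-u^\flat$ is negligible. Proposition 8 gives $\|\mathbf 1_Eu^\flat\|_{X_r}\lesssim h^{-1/p}$.

**Step 2: the other values of $u^\flat$.** Let $u^0=\mathbf 1_{E^c}u^\flat$. Let $\mu$ be the weight (4.1) for $u^\flat$, and let $\mu_0$ be the same sum without the term $h^{10d}$. By Lemma 5,
$$\int_0^T\!\!\int_M\mu_0^2\lessapprox h^{d/2}\sum_{\nu,\nu'}|c_\nu|^2|c_{\nu'}|^2\min\Big(1,\frac{h^{1/2}}{\operatorname{dist}(z_\nu,z_{\nu'})}\Big),$$
where only indices of $u^\flat$ occur. Pairs at distance greater than $h^{1/2-\delta_2}$ contribute at most $h^{\delta_2}$ to the sum. The other pairs contribute $O(h^{2\delta_1-2d\delta_2})=O(h^{\delta_2})$.

Hence the set $\{\mu_0>h^{\delta_2/3}\}$ has measure $\lessapprox h^{d/2+\delta_2/3}$. On this set use $|u^0|\le h^{-d/4-\kappa}$, and off it use Proposition 6. This gives
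$$\int_0^T\!\!\int_M|u^0|^{q_c}\lessapprox h^{-1+\delta_2/3-\kappa q_c}+h^{-1+2\delta_2/(3d)}\lesssim h^{-1+\delta_2/(3d)} .$$
If $q\le q_c$, interpolation with $L^\infty L^2$ shows that $u^0$ is harmless. If $q>q_c$, then $p<q$. Hölder's inequality in time and the height bound give
$$\|u^0\|_{L^pL^q}^q\lessapprox h^{-(d/4+\kappa)(q-q_c)-1+\delta_2/(3d)}\le h^{-q/p+\delta_2/(4d)} ,$$
so $u^0$ is again harmless.

**Step 3: separating $u^\sharp$ into clusters.** Join two indices of $u^\sharp$ if $\operatorname{dist}(z_\nu,z_{\nu'})\le h^{1/2-1/10}$. Call the connected components of this graph *clusters*. Each cluster $\mathcal C$ has diameter at most $h^{1/2-1/10-2\delta_1}\le h^{1/2-11/100}$. Write $u_{\mathcal C}=\sum_{\nu\in\mathcal C}c_\nu u_\nu$.

Let $\mathcal T\subset[0,T]$ be the set of times at which two trajectories from different clusters are within $2\rho h^{1/2}$ of each other. Lemma 5 gives $|\mathcal T|\lessapprox h^{1/10-4\delta_1}$. Lemma 4 gives
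$$\|u^\sharp(t)\|_q\lessapprox h^{-1/p}\sum_{|c_\nu|\ge h^{\delta_1}}|c_\nu|\le h^{-1/p-\delta_1}.$$
Since $(1/10-4\delta_1)/p-\delta_1\ge7\delta_1$, the function $\mathbf 1_{\mathcal T}u^\sharp$ is harmless.

For $t\notin\mathcal T$, the functions $u_{\mathcal C}(t)$ have disjoint supports up to negligible errors. As $p,q,r\ge2$, Minkowski's inequality gives
$$\|\mathbf 1_{\mathcal T^c}u^\sharp\|_{X_r}\le\Big(\sum_{\mathcal C}\|u_{\mathcal C}\|_{X_r}^2\Big)^{1/2}+O(h^\infty).\tag{6.1}$$

**Step 4: one cluster.** Let $z$ be one of the centres in $\mathcal C$, and let $L=h^{-1/8}$. By (H), every centre in $\mathcal C$ stays within $o(Lh^{1/2})$ of $\Phi^t(z)$ under the flow. Let $\chi$ be a bump equal to $1$ on the unit ball, and put $w_\nu=\chi(y/L)\mathcal G_zu_\nu$.

By Lemma 4, $\partial_y^\alpha w_\nu=O(\rho^dL^{|\alpha|})$. Moreover $w_\nu(t)$ is negligible outside a ball of radius $O(\rho)$ contained in $\{|y|\le L/2\}$.

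By (3.1), the operator $\mathcal B+\frac12\langle R(t)y',y'\rangle$ has coefficients $O(h\langle y\rangle^2)$, $O(h^{1/2}\langle y\rangle^2)$ and $O(h^{1/2}\langle y\rangle^3)$ in orders two, one and zero respectively. Hence
$$\|(i\partial_t-H)w_\nu(t)\|_2\lessapprox hL^4+h^{1/2}L^3\lesssim h^{1/8}.$$
Let $w=\sum_{\nu\in\mathcal C}c_\nu w_\nu$. Then $\|w(0)\|_2\lesssim\|c_{\mathcal C}\|$, and
$$\int_0^T\|(i\partial_t-H)w\|_2\,dt\lessapprox h^{1/8-\delta_1}\|c_{\mathcal C}\| .$$
For small $\epsilon$ this integral is $O(\|c_{\mathcal C}\|)$. Duhamel's formula and Minkowski's inequality then give $\|w\|_{X_r}\lesssim\mathcal K\|c_{\mathcal C}\|$.

Undoing $\mathcal G_z$ multiplies $L^q$ norms by $O(h^{-d/4+d/(2q)})=O(h^{-1/p})$. So $\|u_{\mathcal C}\|_{X_r}\lesssim h^{-1/p}\mathcal K\|c_{\mathcal C}\|$. Insert this in (6.1) and use $\sum\|c_{\mathcal C}\|^2\le1$.

Only finitely many smallness conditions were imposed on $\epsilon$, each depending only on $d$ and $p$. ∎

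**Proof of Theorem 1.** For bounded $\lambda$ there is nothing to prove. Take $\epsilon$ from Theorem 10 and $c=\epsilon/200$. By homogeneity and the group law,
$$\sup_{|t|\le4T}\|d\Phi^t\|_{L^\infty(\Omega)}\lesssim T\Lambda(T)^{80}\le\rho^{1/2}.$$
So (H) holds with $2T$ in place of $T$. Since $e^{it\Delta}=U(2\lambda t)$, rescaling time cancels the factor $h^{-1/p}$. The three parts of Theorem 1 now follow from Theorem 10 and the corresponding parts of Proposition 3. ∎

## 7. Sharpness of Theorem 1(b)

On the round sphere $S^d\subset\mathbb R^{d+1}$, let $\lambda$ be a large integer and $N=\lfloor\frac1{10}\sqrt{\lambda/T}\rfloor$. Put
$$f=N^{-1/2}\lambda^{(d-1)/4}\sum_{j=0}^{N-1}(x_1+ix_2)^{\lambda+j},$$
so that $\|f\|_2\approx1$. The $j$-th term has eigenvalue $\lambda(\lambda+d-1)+j(2\lambda+d-1)+j^2$. For $0\le t\le T/\lambda$ we have $tj^2\le1/100$. Hence $|e^{it\Delta}f|\gtrsim N^{1/2}\lambda^{(d-1)/4}$ on the set where
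$$x_1^2+x_2^2\ge1-\lambda^{-1},\qquad\operatorname{dist}\big(\arg(x_1+ix_2)-(2\lambda+d-1)t,\ 2\pi\mathbb Z\big)\le\frac1{10N}.$$
This set has measure $\approx N^{-1}\lambda^{-(d-1)/2}$. Therefore
$$\|e^{it\Delta}f\|_{L^p([0,T/\lambda];L^q)}\gtrsim(T/\lambda)^{1/p}\big(N\lambda^{(d-1)/2}\big)^{2/(dp)}\approx T^{\frac1p-\frac1{dp}} .$$
So the power of $T$ in Theorem 1(b) is optimal.

For $p=2$ and $d\ge3$, normalized zonal harmonics have $L^q$ norm $\approx\lambda^{1/2}$ [BGT]. No universal gain is therefore possible at the endpoint.
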